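# A removal lemma for product spaces, and counting restricted three-term progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every odd prime $p$, a subset of $\mathbb F_p^n$ of constant density contains a constant fraction of all progressions $x,x+a,x+2a$ with $a\in\{0,1\}^n$. This answers a question of Hązła, Holenstein and Mossel and confirms a conjecture of Bhangale, Khot, Liu and Minzer. It follows from an induced removal lemma for product spaces that holds for all pairwise-connected distributions on triples, and for a class of distributions of every arity. That lemma also proves the Alekseev–Filmus conjecture on approximate polymorphisms for the corresponding predicates.

## 1. Introduction

Let $\mu$ be a distribution on a finite product $\Sigma_1\times\dots\times\Sigma_k$. Write $P$ for its support, $\pi_i$ for the projections and $\mu_i$ for the marginals. We assume $\pi_i(P)=\Sigma_i$, and we apply $\pi_i$ coordinatewise to $w\in P^n$.

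Suppose all the marginals are equal. Then $\mu$ is *same-set hitting* if for every $\alpha>0$ there is $\beta>0$ such that, for all $n$ and all $A$ with $\mu_1^n(A)\ge\alpha$,
$$\Pr_{w\sim\mu^n}[\pi_1w,\dots,\pi_kw\in A]\ge\beta .$$
It is necessary that $P$ contain every diagonal point $(a,\dots,a)$. Hązła, Holenstein and Mossel [HHM] asked whether this is sufficient. They singled out as open the uniform distribution on
$$\{000,\,111,\,222,\,012,\,120,\,201\}.$$
This is the case $p=3$ of counting *restricted progressions* $x,x+a,x+2a$ with $x\in\mathbb F_p^n$ and $a\in\{0,1\}^n$.

### Previous results

- [HHM] proved sufficiency for $k=2$ and for distributions of correlation $\rho<1$.
- Dense sets contain at least one nontrivial restricted progression, by the density Hales–Jewett theorem. Bhangale, Khot, Liu and Minzer [BKLM1] showed that density $C(\log\log\log n)^{-c}$ suffices, and left the counting problem open. The usual averaging argument from existence to counting fails for these patterns.
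- In August 2026 the same authors [BKLM2] proved sufficiency for $k=3$ when $\mu$ has no $\mathbb Z$-embedding. (A $\mathbb Z$-embedding consists of maps $\sigma_i:\Sigma_i\to\mathbb Z$, not all constant, with $\sum_i\sigma_i\circ\pi_i=0$ on $P$.) This covers differences in $\{0,1,2\}^n$. They conjectured the result for $\{0,1\}^n$, which their method does not reach.
- Friedgut and Regev [FR] proved a removal lemma for powers of graphs, a case with $k=2$.
- Alekseev and Filmus [AF] conjectured the conclusion of Theorem 2 below for every $P\subseteq\Sigma^k$, with $C=\Sigma$ and $Q=P$. They proved it for Boolean predicates and for predicates whose coordinates are all *flexible*. Coordinate $i$ is flexible if some point of $P$ stays in $P$ under every change of its $i$-th entry.

### New results

**Theorem 1.** For every odd prime $p$ and every $\alpha>0$ there is $\beta>0$ such that, for all $n$ and all $A\subseteq\mathbb F_p^n$ with $|A|\ge\alpha p^n$,
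$$\Pr_{x\in\mathbb F_p^n,\ a\in\{0,1\}^n}[x,\ x+a,\ x+2a\in A]\ge\beta .$$

For $I\subseteq[k]\setminus\{i\}$, say that $i$ is *connected to* $I$ if the bipartite graph on $\Sigma_i\sqcup\pi_I(P)$ with edges $(\pi_iw,\pi_Iw)$, $w\in P$, is connected. This always holds for $I=\emptyset$, and it passes to subsets of $I$.

Say that $P$ has *complexity one* if the indices can be ordered so that, for every $i$, the set $\{i+1,\dots,k\}$ splits into two possibly empty parts, each connected to $i$. This is modelled on Cauchy–Schwarz complexity for linear forms.

For $k=3$, complexity one is equivalent to being *pairwise-connected*, meaning that $i$ is connected to $\{l\}$ whenever $i\ne l$. Triples without a $\mathbb Z$-embedding are pairwise-connected. For general $k$, complexity one holds if each $i$ is connected to $[k]\setminus\{i\}$. That is the condition $\rho<1$, and it holds when all coordinates are flexible.

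**Theorem 2 (induced removal).** Let $P$ have complexity one, let $C$ be a finite set of colours, and let $Q\subseteq C^k$. For every $\varepsilon>0$ there is $\delta=\delta(\mu,C,Q,\varepsilon)>0$ such that the following holds for all $n$. If $f_i:\Sigma_i^n\to C$ satisfy
$$\Pr_{w\sim\mu^n}\big[(f_1(\pi_1w),\dots,f_k(\pi_kw))\notin Q\big]\le\delta,$$
then there are $g_i:\Sigma_i^n\to C$ with $\mu_i^n(f_i\ne g_i)\le\varepsilon$ and
$$(g_1(\pi_1w),\dots,g_k(\pi_kw))\in Q\qquad\text{for every }w\in P^n .$$

**Corollary 3.** Let $P$ have complexity one.

(a) For every $\varepsilon>0$ there is $\delta>0$, independent of $n$, with the following property. If $\mu^n(A_1\times\dots\times A_k)\le\delta$, then one can delete measure at most $\varepsilon$ from each $A_i\subseteq\Sigma_i^n$ so that the product of the remaining sets misses $P^n$.

(b) If the marginals are equal and $P$ contains the diagonal, then $\mu$ is same-set hitting.

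*Proof of Corollary 3 and Theorem 1 from Theorem 2.* For (a), take $f_i=1_{A_i}$ and $Q=\{0,1\}^k\setminus\{(1,\dots,1)\}$, and keep $A_i\cap g_i^{-1}(1)$.

For (b), let $\delta$ be given by (a) for $\varepsilon=\alpha/2k$. If $\mu^n(A^k)\le\delta$, apply (a) with all $A_i=A$. Some $x\in A$ survives all $k$ deletions, and $(x,\dots,x)\in P^n$. This is a contradiction.

For Theorem 1, take $\mu$ uniform on $\{(x,x+a,x+2a):x\in\mathbb F_p,\ a\in\{0,1\}\}$. Its marginals are uniform and its support contains the diagonal. It is pairwise-connected because both $1$ and $2$ generate $\mathbb F_p$. Now apply (b). ∎

The proof uses compactness and gives no explicit bounds. It does not cover restricted progressions of length four or more, and it does not settle the conjectures of [HHM] and [AF] for arbitrary supports.

### Method

Our argument has a parallel in Gishboliner and Shapira's removal lemma for vertex-weighted graphs [GS]. They split the vertices by weight into three parts:

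- boundedly many heavy vertices, which are kept as individuals;
- a medium part of negligible total weight, which is overwritten;
- a light part, which is regular and is repaired according to randomly chosen representatives, as in [AFKS].

We apply an analogous split to the coefficients of low-degree polynomials (Section 3). Heavy coordinates are kept as individuals, and the light parts become Gaussian (Section 4). We then repair the functions according to representatives (Section 6).

The main obstacle identified in [BKLM2] is a lower bound for a Gaussian correlation. For restricted progressions the three Gaussians are linearly dependent. We avoid proving such a bound. The three Gaussians are linear images of one nondegenerate Gaussian indexed by $P$, and we use only that translating it in finitely many coordinates preserves null sets.

The one deep input is the following theorem.

**Inverse Theorem** [BKLM1, Theorem 1]. Let $\lambda$ be a pairwise-connected distribution on a product of three finite sets, with first marginal $\lambda_1$. For every $\eta>0$ there are $D$ and $\eta'>0$ such that the following holds for all $n$. If $1$-bounded complex functions $f,g,h$ satisfy $|\mathbb E_{\lambda^n}f(x)g(y)h(z)|\ge\eta$, then $|\langle f,L\Pi\rangle|\ge\eta'$ for some $L$ of degree at most $D$ with $\|L\|_2\le1$ and some $\Pi(x)=\prod_j\rho_j(x_j)$ with $|\rho_j|\equiv1$. The norm and inner product are those of $L^2(\lambda_1^n)$.

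Here a function has degree at most $D$ if it is a sum of functions that each depend on at most $D$ coordinates.

## 2. The limit setting

Suppose that Theorem 2 fails for some $\varepsilon$. Then there is a sequence of counterexamples whose error probabilities tend to $0$. Each error probability is positive, hence at least $(\min_P\mu)^n$, so the dimensions are unbounded. We may therefore index the counterexamples $(f_{i,n})_{i\le k}$ by their dimension $n$, ranging over an infinite set. Fix a nonprincipal ultrafilter on this set. All limits in $n$ are taken along it.

Let $(\Omega,\omega)$ be a finite probability space with full support. Let $X_\Omega$ be the ultraproduct of the spaces $(\Omega^n,\omega^n)$, with its Loeb measure. We use three standard facts; see [ES] for the construction.

1. A sequence $F_n$ bounded in $L^2$ defines almost everywhere a function $F=\lim F_n$ on $X_\Omega$, and $\mathbb EF=\lim\mathbb EF_n$.
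2. Every bounded measurable function is almost everywhere the limit of a uniformly bounded sequence.
3. A measure-preserving map $\Omega\to\Omega'$ induces a measure-preserving map $X_\Omega\to X_{\Omega'}$.

A *polynomial* on $X_\Omega$ is the limit of a sequence of bounded degree and bounded $L^2$ norm. By hypercontractivity [O, Chapter 10], such a sequence is bounded in $L^q$ for every $q<\infty$. Polynomials therefore form an algebra, and their joint moments are the limits of the finite joint moments.

A *product function* is a limit of functions $\prod_j\rho_{n,j}(x_j)$ with $|\rho_{n,j}|\equiv1$. Put
$$\mathcal S_\Omega=\overline{\operatorname{span}}\{L\Pi: L\text{ a polynomial},\ \Pi\text{ a product function}\}\subseteq L^2(X_\Omega).$$

## 3. Heavy, medium and light

A *kernel of order $d$* is a sequence $T=(T_n)$ of functions $T_n:[n]^d\to\mathbb R$ with bounded $\ell^2$ norms. We call its $d$ arguments *slots*. Modulo kernels of norm zero, these form a Hilbert space under $\langle T,T'\rangle=\lim\langle T_n,T'_n\rangle$.

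A kernel is *increasing* if it is supported on $j_1<\dots<j_d$. Write $1_<$ for the indicator of this region.

The *elementary* kernels of order $1$ are the sequences of point masses. For $d\ge2$ they are the kernels
$$(A\otimes B)(j)=A(j_S)\,B(j_{[d]\setminus S}),$$
where $\emptyset\ne S\subsetneq[d]$ and $A,B$ are kernels.

An increasing kernel is *light* if it is orthogonal to every elementary kernel. For $d=1$ this says $\max_j|T_n(j)|\to0$. For $d\ge2$ it says that every flattening of $T_n$ into a matrix indexed by $[n]^S\times[n]^{[d]\setminus S}$ has operator norm tending to $0$. In either case, for every slot $s$,
$$\lim_n\ \max_{a\in[n]}\ \sum_{j:\,j_s=a}T_n(j)^2=0.\tag{1}$$

**Lemma 4.** For every increasing kernel $T$ and every $\eta>0$ we can write
$$T=T_{\rm heavy}+T_{\rm med}+T_{\rm light},$$
where $T_{\rm heavy}$ is a finite linear combination of elementary kernels, $\|T_{\rm med}\|\le\eta$, and $T_{\rm light}$ is light.

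For $d=1$ this is the limit form of the partition in [GS], with weights $T(j)^2$. For $d\ge2$ it is related to the eigenregular decomposition of De and Servedio [DS].

*Proof.* Let $T_{\rm light}$ be the orthogonal projection of $T$ onto the light kernels. Among increasing kernels, the orthogonal complement of the light ones is the closed span of the kernels $1_<E$ with $E$ elementary. It suffices to approximate each $1_<E$ by finite combinations of elementary kernels. This is trivial for $d=1$.

Let $E=A\otimes B$. We may assume that $A$ and $B$ are increasing and that $\|A_n\|_2=\|B_n\|_2=1$. Then $E_n^2$ is the law of a random $j\in[n]^d$ for which $j_S$ and $j_{[d]\setminus S}$ are independent. Give $a\in[n]$ the weight $\sum_s\Pr[j_s=a]$. For $0<\theta<1$, partition $[n]$ greedily into $O(d/\theta)$ intervals, each of which is a singleton or has weight at most $\theta$.

This cuts $[n]^d$ into boundedly many boxes, and the restriction of $E$ to a box is elementary. Call a box *bad* if a slot in $S$ and a slot outside $S$ use the same non-singleton interval. By independence, the bad boxes have total $E_n^2$-mass at most $d^2\theta$. On every other box, $1_<$ is constant on the support of $E_n$. So $1_<E$ is within $d\sqrt\theta$ of a finite sum of elementary kernels. ∎

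## 4. A model for structured functions

We describe $\mathcal S_\Omega$ by individual coordinates, Gaussians and a compact group. A model combining Gaussians with finite groups appears in the mixed invariance principle of [BKM].

Make the following choices once and for all. They do not depend on $\Omega$.

- **Coordinates.** Choose one representative from each class of sequences $(j_n)$, $j_n\in[n]$, modulo the ultrafilter.
- **Basic kernels.** For each $d$, choose an orthonormal basis of the light kernels of order $d$, with an increasing representative of each element.
- **Frequencies.** In the group $\mathcal F=\prod_n(\mathbb R/\mathbb Z)^n$, let $\mathcal F_0$ be the subgroup of those $v$ with $\lim_n\sum_j\|v_{n,j}\|_{\mathbb R/\mathbb Z}^2<\infty$. It is divisible: lift the entries to $[-\frac12,\frac12)$ and divide. Divisible subgroups are direct summands, so we can fix a decomposition $\mathcal F=\mathcal F_0\oplus\mathcal F_\infty$.

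A *frame* consists of a countable set $J$ of coordinates, a countable set $\mathcal T$ of basic kernels, and a countable subgroup $\Gamma\le\mathcal F_\infty$. Any countably many frames are contained in a single frame.

Fix a frame. Let $H=\operatorname{Hom}(\Gamma,\mathbb R/\mathbb Z)$, a compact metrizable group with dual $\Gamma$. Define $h_{n,j}\in H$ by $h_{n,j}(\gamma)=\gamma_{n,j}$.

Give $\Omega$ a base point $o$. Let $V_\Omega\subseteq\mathbb R^\Omega$ and $H_\Omega\subseteq H^\Omega$ consist of the vectors whose entries sum to zero. For $a\in\Omega$ put $\hat a=\mathbf 1_a-\omega\in V_\Omega$. For $x\in\Omega^n$ and $T\in\mathcal T$ of order $d=d(T)$, define
$$N^T(x)=\sum_jT_n(j)\,\hat x_{j_1}\otimes\dots\otimes\hat x_{j_d},\qquad \Theta(x)=\sum_{j=1}^n(\mathbf 1_{x_j}-\mathbf 1_o)\,h_{n,j}.$$
These give a map
$$\Phi_n:\Omega^n\to G_\Omega:=\Omega^J\times\prod_{T\in\mathcal T}V_\Omega^{\otimes d(T)}\times H_\Omega,$$
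$$\Phi_n(x)=\big((x_{j_n})_{j\in J},\ (N^T(x))_{T\in\mathcal T},\ \Theta(x)\big).$$
Give $G_\Omega$ the product topology. The limit $\Phi=\lim\Phi_n:X_\Omega\to G_\Omega$ exists almost everywhere and is measurable.

Let $\nu_\Omega$ be the product of the following measures:

- $\omega^J$ on $\Omega^J$;
- on each $V_\Omega^{\otimes d}$, the centred Gaussian with the same covariance as $\hat a_1\otimes\dots\otimes\hat a_d$, where the $a_s\sim\omega$ are independent;
- Haar measure on $H_\Omega$.

Since $\omega$ has full support, each of these Gaussians has a positive density on all of $V_\Omega^{\otimes d}$.

Choose a base point of $P$, and use its projections as base points of the $\Sigma_i$. Abbreviate $G_{\Sigma_i},\nu_{\Sigma_i},\mathcal S_{\Sigma_i}$ to $G_i,\nu_i,\mathcal S_i$. Summing over the fibres of $\pi_i$ gives surjections $V_P\to V_{\Sigma_i}$ and $H_P\to H_{\Sigma_i}$. We obtain a continuous map $\pi_i:G_P\to G_i$ that sends $\nu_P$ to $\nu_i$ and satisfies
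$$\pi_i\Phi_n(w)=\Phi_n(\pi_iw)\qquad\text{for every }n\text{ and every }w\in P^n.\tag{2}$$

**Lemma 5.** The law of $\Phi$ is $\nu_\Omega$. Moreover, $F\circ\Phi\in\mathcal S_\Omega$ for every $F\in L^2(\nu_\Omega)$.

*Proof.* **The Gaussian part.** This is a version of the contraction criterion of Nualart and Peccati [NP]; we give a direct proof. Each scalar component of $N^T$ has the form
$$U=\sum_jT_n(j)\prod_s\varphi_s(x_{j_s}),$$
with mean-zero functions $\varphi_s:\Omega\to\mathbb R$. Take such components $U_1,\dots,U_r$, with kernels $T^1,\dots,T^r$; repetitions are allowed.

Expand $\mathbb E\prod_bU_b$ by the moment–cumulant formula. A joint cumulant vanishes unless all the indices involved are equal. Hence
$$\mathbb E\prod_bU_b=\sum_\tau\kappa_\tau\operatorname{val}_n(\tau).$$
Here $\tau$ runs over the partitions of the set of all slots, and $\kappa_\tau$ is a product of cumulants that does not depend on $n$. The number $\operatorname{val}_n(\tau)$ is the sum of $\prod_bT_n^b$ over all assignments of one index in $[n]$ to each block of $\tau$. A term vanishes if some block is a singleton or contains two slots of the same factor. Discard these terms.

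Suppose that every summation index occurs in at least two tensors, and at most once in each. Summing out one index at a time by Cauchy–Schwarz gives
$$\sum\prod_b|T^b_n|\le\prod_b\|T^b_n\|_2.\tag{3}$$

If a block has at least three slots, apply (3) to all the other indices first. This bounds $|\operatorname{val}_n(\tau)|$ by a constant times $\sum_at_1(a)t_2(a)t_3(a)$. Each $t_l(a)$ is the norm of a slice of a light kernel, obtained by setting one slot to $a$. By (1) and Cauchy–Schwarz, this sum tends to $0$.

Now suppose that all blocks are pairs, and that the slots of $T^b$ paired with slots of $T^{b'}$ form a nonempty proper subset of the slots of $T^b$. Sum over those shared indices first. The resulting tensor has norm at most $\|T_n^{b'}\|_2$ times the operator norm of a flattening of $T_n^b$. This tends to $0$, so $\operatorname{val}_n(\tau)\to0$ by (3).

The remaining partitions match the factors in pairs along all their slots. They sum to $\sum_{\text{matchings}}\prod_{\{b,b'\}}\mathbb E\,U_bU_{b'}$, which is Wick's formula. So the limits of the $N^T$ are jointly Gaussian. The basic kernels are increasing and orthonormal, so the covariances are those of $\nu_\Omega$.

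**The coordinates.** The coordinates in $J$ are independent with law $\omega$. Fix finitely many of them. By (1), deleting from $T$ all entries that involve these coordinates changes $T$ by a kernel of norm zero. So they are independent of the Gaussians.

**The compact part.** Write $e(t)=e^{2\pi it}$. A character $\chi$ of $H_\Omega$ is given by elements $\gamma^a\in\Gamma$, $a\in\Omega$, with $\gamma^o=0$, and
$$\chi(\Theta(x))=\prod_je(\gamma_{n,j}^{x_j}).\tag{4}$$
Let $v_j$ be the variance of the $j$-th factor. Then $v_j\ge c\max_a\|\gamma^a_{n,j}\|^2_{\mathbb R/\mathbb Z}$ for some $c=c(\omega)>0$. If $\chi$ is nontrivial, some $\gamma^a$ lies outside $\mathcal F_0$, so $\sum_jv_j\to\infty$. The projection of (4) onto functions of degree at most $D$ then has squared norm
$$\sum_{|I|\le D}\prod_{j\in I}v_j\prod_{j\notin I}(1-v_j)\le2^D\prod_j(1-v_j/2)\to0.$$
Thus, in the limit, $\chi(\Theta)$ is orthogonal to every polynomial.

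Functions of finitely many coordinates, multiplied by monomials in the Gaussians, span a dense subspace of $L^2$ of the first two factors of $G_\Omega$. So $\chi(\Theta)$ has conditional mean zero given those factors. Hence $\Theta$ is Haar distributed and independent of them.

Finally, multiplying these spanning functions by characters gives a set with dense span in $L^2(\nu_\Omega)$. By (4), each member pulls back to a function $L\Pi$. This proves the second assertion. ∎

**Lemma 6.** Every element of $\mathcal S_\Omega$ is almost everywhere a Borel function of $\Phi$, for some frame.

*Proof.* Call such a function *covered*. Since countably many frames lie in one frame, covered functions are closed under linear combinations, products and $L^2$ limits. It suffices to cover polynomials and product functions.

For polynomials, induct on the degree $d$; constants are covered. Fix a real orthonormal basis of the mean-zero functions on $\Omega$. The homogeneous part of degree $d$ is a finite linear combination of functions
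$$U_T=\lim_n\sum_{j_1,\dots,j_d\text{ distinct}}T_n(j)\prod_s\varphi_s(x_{j_s}),$$
with $T$ increasing and the $\varphi_s$ in this basis. The formula makes sense for any kernel. Splitting the sum according to the order of the indices gives $\|U_T\|_2\le d!\,\|T\|$. By Lemma 4 we need only treat light and elementary $T$.

- If $T$ is basic, $U_T$ is a linear function of $N^T$. Every light kernel is a norm limit of finite combinations of basic kernels.
- If $T$ is elementary of order $1$, then $U_T$ is a function of one coordinate.
- If $T=A\otimes B$, define $U_A$ and $U_B$ using the $\varphi_s$ of their respective slots. Every term of $U_AU_B-U_T$ has a repeated index. So $U_A$, $U_B$ and $U_AU_B-U_T$ are polynomials of degree less than $d$, and induction applies.

Up to a constant factor, a product function is $\lim\prod_je(v^{x_j}_{n,j})$, with $v^a\in\mathcal F$ and $v^o=0$. Write $v^a=b^a+\gamma^a$ with $b^a\in\mathcal F_0$ and $\gamma^a\in\mathcal F_\infty$. The factor coming from the $\gamma^a$ is covered, by (4). Lift the $b^a_{n,j}$ to $[-\frac12,\frac12)$. The other factor is a constant times $e(L)$, where
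$$L=\lim_n\sum_j\big(b^{x_j}_{n,j}-\mathbb E\,b_{n,j}^{x_j}\big).$$
These sums have bounded variance on a set of $n$ in the ultrafilter. So $L$ is a polynomial, and $e(L)$ is covered. ∎

## 5. Passing to the model

We need a version of the Inverse Theorem that allows a structured weight depending on all of $w$.

**Lemma 7.** Let $i$ be connected to both $I$ and $I'$. For $w\in X_P$ write $x=\pi_iw$, $y=\pi_Iw$ and $z=\pi_{I'}w$. If $f,g,h$ are bounded and measurable, $f\perp\mathcal S_i$, and $W\in\mathcal S_P$, then
$$\mathbb E\,f(x)g(y)h(z)W(w)=0 .$$

*Proof.* We may assume that $W=L\Pi$ and that $f,g,h$ are limits of $1$-bounded sequences.

Let $(x,x',u)$ be distributed as the $n$-th power of any fixed pairwise-connected distribution with first marginal $\mu_i$. We claim that
$$\lim\mathbb E\,f_n(x)\overline{f_n(x')}K_n(u)=0\quad\text{whenever }K_n\text{ is bounded in }L^2.\tag{5}$$
For uniformly bounded $K_n$, a nonzero limit would give, by the Inverse Theorem, an element of $\mathcal S_i$ not orthogonal to $f$. The general case follows by truncation, since $\mathbb E|K_n|1_{|K_n|>t}\le\|K_n\|_2^2/t$.

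Now work at finite $n$ and omit the subscript. Let $w'$ be a conditionally independent copy of $w$ given $z$, with projections $x'$ and $y'$. The pairs $(w_j,w'_j)$ are independent and identically distributed. By Cauchy–Schwarz,
$$|\mathbb E\,fghL\Pi|^2\le\mathbb E\Big[f(x)\overline{f(x')}\cdot g(y)\overline{g(y')}\,\Pi(w)\overline{\Pi(w')}\cdot M\Big],\tag{6}$$
where $M=L(w)\overline{L(w')}$. As a function of the pairs, $M$ has degree at most some constant $D$. Its norm $\|M\|_2\le\|L\|_4^2$ is bounded.

Fix $0<\theta<1$, and mark each $j\in[n]$ independently with probability $\theta$. Define a string $u$ as follows.

- If $j$ is marked and $w_j=w'_j$, put $u_j=(*,y_j)$.
- Otherwise let $u_j$ record $w_j$, $w'_j$ and whether $j$ is marked.

Then $u$ determines $y$ and $y'$. It also determines $\Pi(w)\overline{\Pi(w')}$, because coordinates with $w_j=w'_j$ contribute $1$.

Let $M'$ be obtained from $M$ by averaging over the marked pairs. This is a function of $u$, and $\|M'\|_2\le\|M\|_2$. A set of at most $D$ coordinates contains a marked one with probability at most $D\theta$. The orthogonal (Efron–Stein) decomposition of $M$ therefore gives
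$$\|M-M'\|_2^2\le D\theta\|M\|_2^2.$$

We check that $(x_j,x'_j,u_j)$ is pairwise-connected. The graph of $(x_j,u_j)$ contains a copy of the connected graph of $(x_j,y_j)$, on the symbols $(*,y_j)$. Every other value of $u_j$ has a neighbour in $\Sigma_i$, so the whole graph is connected. The same holds for $(x'_j,u_j)$. The graph of $(x_j,x'_j)$ contains every pair of symbols with a common neighbour in the connected graph of $(x_j,z_j)$, including all pairs $(a,a)$. So it is connected too.

If we replace $M$ by $M'$, the right side of (6) tends to $0$ by (5). The replacement costs $O(\sqrt\theta)$, and $\theta$ is arbitrary. ∎

Return to the counterexamples, and put $F_{i,c}=\lim1[f_{i,n}=c]$. By Lemma 6, choose one frame such that, for all $i$ and $c$, the orthogonal projection of $F_{i,c}$ onto $\mathcal S_i$ is a function of $\Phi$. By Lemma 5, all square-integrable functions of $\Phi$ lie in $\mathcal S_i$. The projection is therefore the conditional expectation
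$$\mathbb E[F_{i,c}\mid\Phi]=q_{i,c}(\Phi).\tag{7}$$
We choose the $q_{i,c}:G_i\to[0,1]$ Borel, with $\sum_cq_{i,c}=1$ everywhere.

**Lemma 8.** There is a Borel set $\mathcal O\subseteq G_P$ with $\nu_P(\mathcal O)=1$ and the following property. If $s\in\mathcal O$ and $q_{i,c_i}(\pi_is)>0$ for every $i$, then $(c_1,\dots,c_k)\in Q$.

*Proof.* Fix $(c_1,\dots,c_k)\notin Q$. The error probabilities tend to $0$, so $\mathbb E\prod_iF_{i,c_i}(\pi_iw)=0$.

Order the indices as in the definition of complexity one. Replace $F_{i,c_i}$ by $q_{i,c_i}\circ\Phi$ for $i=1,\dots,k$ in turn. At step $i$:

- the difference of the two functions is bounded and orthogonal to $\mathcal S_i$;
- the factors already replaced form a bounded function of $\Phi(w)$ by (2), so their product lies in $\mathcal S_P$;
- the later factors split into two groups, each connected to $i$.

By Lemma 7, no step changes the expectation. Lemma 5 now gives
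$$\int_{G_P}\prod_iq_{i,c_i}(\pi_is)\,d\nu_P(s)=0 .$$
The integrand is nonnegative, so it vanishes almost everywhere. Intersect over the finitely many tuples outside $Q$. ∎

## 6. The repair

Lemma 8 concerns almost every point of the model, whereas Theorem 2 concerns every $w\in P^n$. We bridge this by sending each point of the model to a nearby random representative, in a way that commutes with the projections.

Enumerate $J$ and $\mathcal T$. For $m\ge1$, let $J_m$ and $\mathcal T_m$ consist of their first $m$ elements, or all their elements if there are fewer. Choose a random *seed* $(a,Z,\xi)\in G_P$ with independent components:

- $a\sim\mu^J$;
- $Z=(Z^T)_{T\in\mathcal T}$ has the Gaussian law appearing in $\nu_P$;
- $\xi$ has Haar law on $H_P$, conditioned on the open ball of radius $1/m$ about $0$ in a fixed invariant metric.

The seed defines a map $R:G_P\to G_P$ that acts on the three factors as follows.

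- It keeps the coordinates in $J_m$, and overwrites each coordinate $j\in J\setminus J_m$ by $a_j$.
- It replaces the component $N^T$ by $\sqrt{1-1/m}\,N^T+\sqrt{1/m}\,Z^T$ if $T\in\mathcal T_m$, and by $Z^T$ otherwise.
- It adds $\xi$ to the component in $H_P$.

Define $R_i:G_i\to G_i$ by the same rules, using the seed $\pi_i(a,Z,\xi)$. Then
$$\pi_i\circ R=R_i\circ\pi_i.\tag{8}$$

**Lemma 9.** Let $E\subseteq G_i$ be a Borel set.

(a) For every $s\in G_P$, the law of $R(s)$ is absolutely continuous with respect to $\nu_P$.

(b) The function $s\mapsto\Pr[R_i(s)\in E]$ is continuous on $G_i$.

(c) If $s\sim\nu_i$ is independent of the seed, then $\Pr[s\in E,\ R_i(s)\notin E]\to0$ as $m\to\infty$.

*Proof.* (a) The components of $R(s)$ are independent, and all but finitely many have their law under $\nu_P$. Each exceptional law is a point mass in $P$, a nondegenerate Gaussian, or a measure with a density on $H_P$. Each of these is absolutely continuous with respect to the corresponding factor of $\nu_P$.

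(b) The law of $R_i(s)$ depends on finitely many discrete coordinates of $s$, and on finitely many translations of fixed densities. Here $\pi_i\xi$ has a density because $\pi_i$ sends Haar measure to Haar measure. Translation is continuous in $L^1$, so the law is continuous in total variation.

(c) The point $R_i(s)$ again has law $\nu_i$. In a product metric, its distance from $s$ tends to $0$ in probability as $m\to\infty$. For every bounded Lipschitz function $\psi$ we therefore have
$$\limsup_{m\to\infty}\mathbb E\,|1_E(s)-1_E(R_is)|\le2\|1_E-\psi\|_{L^1(\nu_i)} .$$
Such functions are dense in $L^1(\nu_i)$. ∎

*Proof of Theorem 2.* Put $E_{i,c}=\{q_{i,c}>0\}$. For each $i$ these sets cover $G_i$. By Lemma 9(c), fix $m$ so large that
$$\sum_{i,c}\Pr[s\in E_{i,c},\ R_i(s)\notin E_{i,c}]<\varepsilon,\tag{9}$$
where $s\sim\nu_i$ in the terms with index $i$.

Given $n$ and the seed, define $g_i:\Sigma_i^n\to C$ as follows. Let $g_i(x)=f_{i,n}(x)$ if $R_i\Phi_n(x)\in E_{i,f_{i,n}(x)}$. Otherwise let $g_i(x)$ be the first colour $c$, in a fixed order, with $R_i\Phi_n(x)\in E_{i,c}$.

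**The repair is exact.** Fix $n$. The set $P^n$ is finite, so by Lemma 9(a), almost surely $R\Phi_n(w)\in\mathcal O$ for every $w\in P^n$. By (2) and (8),
$$\pi_i\big(R\Phi_n(w)\big)=R_i\Phi_n(\pi_iw)\in E_{i,\,g_i(\pi_iw)} .$$
Lemma 8 then gives $(g_1(\pi_1w),\dots,g_k(\pi_kw))\in Q$ for every $w\in P^n$.

**The repair is small.** Let $\psi_{i,c}(s)=\Pr[R_i(s)\notin E_{i,c}]$. Averaged over the seed, $\sum_i\mu_i^n(g_i\ne f_{i,n})$ equals
$$\sum_{i,c}\mathbb E_{x\sim\mu_i^n}\big[1[f_{i,n}(x)=c]\;\psi_{i,c}(\Phi_n(x))\big].$$
The functions $\psi_{i,c}$ are bounded, and they are continuous by Lemma 9(b). By (7) and Lemma 5, the limit of this sum in $n$ is
$$\sum_{i,c}\mathbb E\big[F_{i,c}\,\psi_{i,c}(\Phi)\big]=\sum_{i,c}\int q_{i,c}\,\psi_{i,c}\,d\nu_i .$$
Since $q_{i,c}\le1_{E_{i,c}}$, this is less than $\varepsilon$ by (9).

Hence for some $n$ and some seed, the functions $g_i$ satisfy the constraint on all of $P^n$, and $\mu_i^n(g_i\ne f_{i,n})<\varepsilon$ for every $i$. This contradicts the choice of $(f_{i,n})$ as a counterexample. ∎
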